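\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\HH}{\mathcal{H}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fl}{\mathfrak{l}}
\newcommand{\fD}{\mathfrak{D}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\eps}{\varepsilon}

\begin{document}
\title{Unlikely intersections on products of compact Shimura curves}
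\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
Habegger and Pila \cite{hp12} proved the Zilber--Pink conjecture for curves in $Y(1)^n$ whose coordinates have different degrees, and Daw and Orr \cite{daworr} proved it for curves through the point at infinity. Here we treat curves over $\Qb$ in a power of a compact Shimura curve, over any totally real field, and we allow equal degrees. We prove the conjecture provided that the symmetric pairs of coordinates, if there are any, have an index in common. A pair is symmetric if exchanging its two coordinates preserves the projection of the curve, up to Hecke translation and Galois conjugation.

The proof rests on a lower bound for Galois orbits. We obtain it from an identity between N\'eron--Tate heights, which comes from the rank zero quotient of the Jacobian of $X_0(\fn)$, and from a bound for the congruences between two points of $X_0(\fn)$.
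\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
Let $F\subset\R$ be a totally real field, and let $B$ be a quaternion division algebra over $F$ which splits at the given real place and at no other. Let $S$ be a Shimura curve attached to $B$. It is compact. The special subvarieties of $S^n$ are cut out by conditions of two kinds: a coordinate equals a given CM point, or a pair of coordinates lies on a given Hecke curve. Suppose that $C\subset S^n$ is a curve satisfying no such condition identically. The conjecture of Zilber \cite{zilber} and Pink \cite{pink} predicts that only finitely many points of $C$ lie on special subvarieties of codimension at least 2.

Most of what is known concerns the modular curve $Y(1)$. Habegger and Pila \cite{hp12} proved the conjecture for curves in $Y(1)^n$ whose non-constant coordinates have distinct degrees, with at most one exceptional pair, and Orr \cite{orr} extended their method to Hecke correspondences on $\mathcal{A}_g$. Using Andr\'e's G-function method \cite{andreG}, Daw and Orr \cite{daworr} treated curves through $(\infty,\ldots,\infty)$. Recent preprints settle the case of curves over $\Qb$ in the threefolds $\mathcal{A}_2$ \cite{openai} and $Y(1)^3$ \cite{papas}.

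The difficulty in all of this work is to show that a point of $C$ on a Hecke curve of large degree has many Galois conjugates. If the two coordinates have different degrees, this follows by comparing their heights. If the degrees are equal, the comparison says nothing, and on a compact curve there is no degenerate fibre to expand around. As far as we know, no general result has been published for such curves in $S^n$ with $n\geq4$.

In this paper we replace the condition on degrees by a much weaker one.

\begin{definition}
An irreducible curve $C\subset S^2$ over $\Qb$ is \emph{symmetric} if there are Hecke curves $W_1,W_2$ and $\sigma\in\mathrm{Gal}(\Qb/F)$ with the following property: for each $(a,b)\in C$ there is $(a',b')\in C^\sigma$ with $(a,b')\in W_1$ and $(b,a')\in W_2$. For a curve in $S^n$, a pair of indices is \emph{symmetric} if the corresponding projection to $S^2$ is a symmetric curve.
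\end{definition}

The two projections of a symmetric curve have the same degree and the same ramification indices; see Section \ref{examples}.

\begin{theorem}[Main theorem]\label{main}
Let $C\subset S^n$ be an irreducible curve over $\Qb$ which lies in no special subvariety of positive codimension. Suppose that some index belongs to every symmetric pair. Then only finitely many points of $C$ lie on special subvarieties of codimension at least $2$.
\end{theorem}

The hypothesis holds in particular when at most one pair is symmetric. We do not prove the conjecture for the remaining curves, and Section \ref{symmetric} explains what goes wrong for them. The Main theorem follows from a bound which needs only one Hecke relation.

\begin{theorem}\label{orbits}
Let $C\subset S^2$ be an irreducible curve over $\Qb$ which is not symmetric. There is $c>0$ such that every point of $C$ with non-CM coordinates on a Hecke curve of degree $N$ has degree at least $cN^c$ over $F$.
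\end{theorem}

Such a point gives a point of a curve $X_0(\fn)$, so this is a question about points of low degree. Over a fixed number field these were studied by Mazur \cite{mazur} for modular curves and by Arai and Momose \cite{arai} for Shimura curves over $\Q$. We need degrees growing like a power of the level. Theorem \ref{lowdegree} shows that in this range a non-CM point is Galois conjugate to its Atkin--Lehner image, up to a small Hecke correspondence.

Several of the ideas in the proof are borrowed. The use of a rank zero quotient is due to Mazur and, in the form defined by $L$-values, to Merel \cite{merel}. Parent \cite{parent} combined it with Mumford's inequality \cite{mumford} to bound heights of quadratic points. Bilu and Parent \cite{biluparent} played a height bound against an isogeny estimate. Our bound for congruences is a version in several variables of the principle behind Weil's decomposition theorem and Bombieri's theorem on global relations (see \cite{bombieri}, \cite{andreG}), with a congruence cover in place of the G-functions.

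\section{Heights and the quotient of rank zero}
In this section we prove the theorem on points of low degree, assuming three estimates which are established in Section \ref{input}. Constants may depend on $B$, on the curve $C$ and on the small exponents $\eps$ and $\eta$. Exponents written $O(1)$ or $A$ do not depend on $\eps$ or $\eta$.

\subsection{The curves $X_0(\fn)$}\label{curves}
Let $\fD$ be the discriminant of $B$ and $\OO_\fn$ an Eichler order of level $\fn$ prime to $\fD$. The curve $X_0(\fn)$ over $F$ has complex points
\[
B^\times\backslash\HH^\pm\times\widehat{B}^\times/\widehat{F}^\times\widehat{\OO}_\fn^\times,
\]
and the number of its geometric components does not depend on $\fn$. We write $w$ for its Atkin--Lehner involution of norm $\fD\fn$.

The curve $X_0(1)$ is uniformised by Fuchsian groups at the real places and by \v{C}erednik groups at the primes dividing $\fD$ \cite{cerednik}. The torsion elements of these groups generate only finitely many quadratic extensions of $F$. Choose coprime ideals $\fn_1$ and $\fn_2$, each divisible by a large inert prime for each of these extensions. The groups of level $\fn_1$ and of level $\fn_2$ are then torsion-free. Theorems \ref{main} and \ref{orbits} do not depend on the level of $S$, so we take $S=X_0(\fn_0)$ with $\fn_0=\fn_1\fn_2$.

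From now on $X=X_0(\fn)$, where $\fn_0\mid\fn$ and $N=\Nm\fn$ is large. Let $p_1\colon X\to S$ be the natural map and put $p_2=p_1w$. Both are \'etale of degree $N^{1+o(1)}$.

A Hecke curve is the image of $z\mapsto([z,g],[z,g'])$ for $z\in\HH$, and two points are \emph{isogenous} if they form a point of a Hecke curve. A non-CM point $z$ has trivial stabiliser in $B^\times/F^\times$. A point $[z,g]$ of $X$ therefore amounts to a path of length $v_\fp(\fn)$ in the Bruhat--Tits tree at each $\fp\nmid\fD$, and a sign at each $\fp\mid\fD$. The involution $w$ reverses the paths, and $p_1$ keeps their initial segments. For isogenous non-CM points $a,b\in S$ put
\[
\delta(a,b)=\prod_{\fp\nmid\fD}\Nm\fp^{d_\fp},
\]
where $d_\fp$ is the distance between the initial vertices. Put $\delta(a,b)=\infty$ if $a$ and $b$ are not isogenous. The function $\delta$ is Galois invariant and submultiplicative, and $\delta(p_1x,p_2x)=N$. The Hecke curve through $(a,b)$ has degree $\gg\delta(a,b)$ and $\ll\delta(a,b)^2$.

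\begin{definition}
Two non-CM points $x,y\in X$ are \emph{$K$-parallel} if $\delta(p_1x,p_1y)\leq K$ and $\delta(p_2x,p_2y)\leq K$. They are \emph{$K$-crossed} if $x$ and $wy$ are $K$-parallel.
\end{definition}

\subsection{The height identity}
\subsubsection{Introduction}
Let $J=\mathrm{Pic}^0(X)$. We send a point $x$ to the class of $x-\omega/m$ in $J(\Qb)\otimes\R$, where $\omega$ is the canonical class of its component and $m=\deg\omega$. This map commutes with Hecke correspondences, because they are \'etale. We write $\langle x,y\rangle$ for the absolute N\'eron--Tate pairing.

The sum of the conjugates of $x$ lies in $J(F)\otimes\R$, so it is supported on forms whose central $L$-value vanishes. We do not need to know which forms these are. The approximate functional equation expresses the central value through Hecke operators, and this gives a linear relation between the Hecke translates of any rational divisor.

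\subsubsection{Precise formulation}
For an ideal $\fa$ let
\[
T_\fa[z,g]=\sum_b[z,gb],
\]
where $b$ runs over the elements of $\widehat{\OO}_\fn$ of reduced norm $\fa$, modulo $\widehat{\OO}_\fn^\times$. This correspondence is defined over $F$ and commutes with $w$. We note three properties.

First, $\deg T_\fa\ll\Nm\fa^{1+\eps}$, uniformly in $\fn$. Indeed, locally $b$ amounts to a map of lattices of index $\Nm\fp^k$, with a cyclic level structure on the target containing the image of the given one. If the kernel meets the given structure in a subgroup of order $\Nm\fp^e$, there are at most $2\Nm\fp^{k-e}$ kernels, and at most $2\Nm\fp^e$ structures for each.

Second, for non-CM $x$, each point of $T_\fa x$ is $\Nm\fa$-parallel to $x$.

Third, suppose that $x$ is non-CM and that $y$ occurs in some $T_\fa x$. Then there is an ideal $\fa_0$ such that $y$ occurs exactly for $\fa=\fa_0\mathfrak{c}^2$ with $\mathfrak c$ integral, each time with multiplicity one.

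Put $r=[F:\Q]$ and $Q=(2\pi)^{-r}|d_F|\,\Nm(\fD\fn)^{1/2}$, and let
\[
V(y)=\frac1{2\pi i}\int_{(2)}\Gamma(1+s)^ry^{-s}\frac{ds}{s}.
\]
This is the probability that a product of $r$ independent exponential variables exceeds $y$. So $0<V\leq1$, and $V$ tends to $1$ at zero and decays faster than any power at infinity.

\begin{proposition}\label{identity}
For $D\in J(F)\otimes\R$ and $M>0$ we have
\begin{equation}\label{afe}
\sum_\fa\frac{V(\Nm\fa/M)}{\Nm\fa}\langle D,T_\fa D\rangle=\sum_\fa\frac{V(M\,\Nm\fa/Q^2)}{\Nm\fa}\langle D,wT_\fa D\rangle.
\end{equation}
\end{proposition}
\begin{proof}
The holomorphic differentials on $X$ decompose according to Hilbert newforms $f$ of parallel weight 2 and trivial character. On the $f$-part consider the operator
\[
\Lambda(s)=Q^s\Gamma(s)^r\sum_\fa T_\fa\,\Nm\fa^{-s}.
\]
Up to an exponential factor, its matrix coefficients are Godement--Jacquet zeta integrals. The test function is the characteristic function of $\widehat{\OO}_\fn$ at the finite places and a Gaussian at the ramified real places. At the split real place it is a Gaussian times a harmonic polynomial of degree 2. The Fourier transform fixes the Gaussians and multiplies the last function by $-1$. The dual lattice of $\widehat{\OO}_\fn$ is $\mathfrak{d}_F^{-1}w^{-1}\widehat{\OO}_\fn$, where $\mathfrak d_F$ is the different. By \cite[Theorems 3.3 and 13.8]{gj}, $\Lambda(s)$ is therefore the completed $L$-function of $f$ times an entire function, it is bounded in vertical strips, and
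\[
\Lambda(s)=-w\Lambda(2-s).
\]
Suppose that $L(f,1)=0$. Then $\Lambda(1+s)(M/Q)^s/s$ is entire. Moving its integral from $\mathrm{Re}\,s=2$ to $\mathrm{Re}\,s=-2$ shows that
\[
\Xi=\sum_\fa\frac{V(\Nm\fa/M)}{\Nm\fa}T_\fa-\sum_\fa\frac{V(M\,\Nm\fa/Q^2)}{\Nm\fa}wT_\fa\in\mathrm{End}_F(J)\otimes\R
\]
vanishes on the $f$-part.

Now $J$ is isogenous to a product of the abelian varieties $A_f$. Zhang \cite[Theorem A]{zhang01}, extending work of Kolyvagin and Logach\"ev, proved that $A_f(F)$ is finite when $L(f,1)\neq0$, provided that $r$ is odd or some prime exactly divides the conductor of $f$. This holds here: if $r$ is even then $\fD\neq1$, and each prime of $\fD$ exactly divides the conductor. Let $J'$ be the sum of the isotypic parts of $J$ with infinitely many $F$-points. Then $\Xi$ vanishes on the Lie algebra of $J'$, hence in $\mathrm{End}_F(J')\otimes\R$. So $\Xi D=0$.
\end{proof}

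\subsection{Points of low degree}\label{low}
Fix a Weil height $h\geq1$ on $S$ for the canonical class, and put $h(x)=h(p_1x)$ for $x\in X$. In Section \ref{discs} we define a number $\pi(x,y)\geq0$, which measures how close $x$ is to $y$ at all places together. We assume the following input.
\begin{itemize}
\item[(i)] For isogenous non-CM points $a,b\in S$,
\[
|h(a)-h(b)|\ll(\log2\delta(a,b))^2\quad\text{and}\quad\delta(a,b)\ll\bigl([F(a,b):F]\,h(a)\bigr)^{O(1)}.
\]
\item[(ii)] We have $\langle x,x\rangle=h(x)+O(N^\eps+h(x)/N)$, and for $x\neq y$,
\[
-\pi(x,y)-O(N^\eps)\leq\langle x,y\rangle\leq N^{-1+\eps}(h(x)+h(y)).
\]
\item[(iii)] There is a constant $A$ with the following property. Fix $\eta>0$, let $N$ be large and let $\kappa\geq N^\eta$. Let $x\neq y$ be non-CM points with $\kappa^A\leq\min(N,h(x))$ and $h(y)\leq2h(x)$, which are not $\kappa^A$-crossed. Then $\pi(x,y)\leq h(x)/\kappa$.
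\end{itemize}

\begin{theorem}\label{lowdegree}
For each $\beta>0$ there is $c>0$ such that the following holds for large $N$. If $x\in X(\Qb)$ is not CM and $[F(x):F]\leq N^c$, then $x$ and $x^\sigma$ are $N^\beta$-crossed for some $\sigma\in\mathrm{Gal}(\Qb/F)$.
\end{theorem}
\begin{proof}
Let $x_1,\ldots,x_d$ be the conjugates of $x$, let $D$ be their sum and put $h=h(x)$. Suppose that no $x_i$ and $x_j$ are $N^\beta$-crossed. By (i) there is $0<c_1<1$ such that $h\geq N^{c_1}$ whenever $c$ is small. Put $M=N^\eta$ and $\kappa=M^4$, where $\eta$ is so small that $M^2\kappa^{A+1}\leq N^{\min(\beta,c_1)}$. Take $c\leq\eta/2$, and take $\eps$ much smaller than $\eta$. We expand both sides of \eqref{afe} into terms $\langle x_i,y\rangle$.

On the right, $y$ runs over $wT_\fa x_j$. By (i) and the upper bound in (ii), the terms with $y\neq x_i$ add up to at most a constant times
\[
d^2hN^{-1+2\eps}\sum_\fa\Nm\fa^{2\eps}V(M\,\Nm\fa/Q^2)\ll d^2hN^{4\eps}/M.
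\]
If $y=x_i$, then $x_i$ and $x_j$ are $\Nm\fa$-crossed, so $\Nm\fa>M$. By the third property of $T_\fa$, these terms contribute $O(d^2h/M)$. The right-hand side is thus at most $o(dh)$.

On the left, $y$ runs over $T_\fa x_j$. The terms with $y=x_i$ are positive, and those with $\fa=1$ already contribute $(1+o(1))dh$. The terms with $\Nm\fa>M^2$ contribute $o(dh)$, by the Cauchy--Schwarz inequality and the decay of $V$. For each remaining term we have $h(y)\leq2h$. Moreover $x_i$ and $y$ are not $\kappa^A$-crossed, since otherwise $x_i$ and $x_j$ would be $M^2\kappa^A$-crossed. By (ii) and (iii), $\langle x_i,y\rangle\geq-2h/\kappa$. These terms have total weight $O(d^2M^3)$, so they contribute at least $-O(d^2h/M)$. The left-hand side is thus at least $(1-o(1))dh$, a contradiction.
\end{proof}

\section{The input}\label{input}
We now prove (i), (ii) and (iii). They are Propositions \ref{isogeny}, \ref{pairing} and \ref{congruences}. A sum over $v$ runs over the places of a number field $k$ over which everything is defined, with weights $[k_v:\Q_v]/[k:\Q]$.

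\subsection{Discs}\label{discs}
Let $W$ be a curve whose components have genus at least 2. At a finite place $v$, each $a\in W(\CC_v)$ lies in a largest open disc of the Berkovich curve, namely its component in the complement of the skeleton. We identify this with the unit disc centred at $a$, and write $U_v(a,\rho)$ for the subdisc of radius $\rho$. Giving the differential of the coordinate norm 1 defines the metric of the stable model on $\omega_W$. At an infinite place we use the hyperbolic metric. When $W$ is \'etale over $S$, we then take for $U_v(a,1)$ the ball of a fixed radius smaller than the injectivity radius of $S$. By Schwarz's lemma, an \'etale map $u$ sends $U_v(a,\rho)$ into $U_v(ua,\rho)$.

\begin{lemma}\label{split}
Let $u\colon W\to W'$ be finite \'etale of degree $e$, and let $v$ lie above $\fp$ and $p$. Then $u$ splits over each disc $U_v(a,1/2e)$. It splits over $U_v(a,1)$ if $p>e$. It also does so if $u$ is a degeneracy map between Shimura curves of maximal level at $\fp\nmid\fD$. If $u$ splits over all discs of radius $\rho$, then the metrics on $\omega_W$ and $u^*\omega_{W'}$ differ by a factor of at most $1/\rho$.
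\end{lemma}
\begin{proof}
Dwork and Robba \cite{dworkrobba} show that an \'etale cover of degree $e$ of the open unit disc splits if $p>e$, and that it splits over the radius $p^{-j-1/(p-1)}$ if $p^j\leq e<p^{j+1}$. In the case of maximal level, both curves have good reduction and $u$ extends to an \'etale map of smooth models. This is in \cite{carayol} for small levels, and it passes to torsion-free levels by purity. The last claim is Schwarz's lemma applied to $u$ and to its local inverses.
\end{proof}

Put $\rho_v=N^{-3}$ for $v\mid\fD\fn$ and $\rho_v=1$ otherwise, so that $\sum_v\log(1/\rho_v)\ll(\log N)^2$. For $x\in X$ let $U_v(x)$ be the sheet of $p_1$ through $x$ over $U_v(p_1x,\rho_v)$. Let $s$ be a coordinate identifying it with the unit disc, with $s(x)=0$. For $y\neq x$ define
\[
\pi_v(x,y)=\begin{cases}-\log|s(y)|_v&\text{if }y\in U_v(x),\\0&\text{otherwise,}\end{cases}
\qquad\pi(x,y)=\sum_v\pi_v(x,y).
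\]

\subsection{Heights of isogenous points}
\begin{proposition}\label{isogeny}
Statement \textup{(i)} holds. Moreover $|h(p_1y)-h(p_2y)|\ll(\log N)^2$ for every $y\in X(\Qb)$.
\end{proposition}
\begin{proof}
Let $W$ be the normalisation of the Hecke curve through $(a,b)$, and put $\delta=\delta(a,b)$. Its two maps to $S$ have degree $\ll\delta^2$, and its level is maximal outside $O(\log2\delta)$ primes. By Lemma \ref{split}, both $h(a)$ and $h(b)$ are within $O((\log2\delta)^2)$ of the height on $W$ for $\omega_W$. The same argument applies to $X$.

For the second inequality we use the unitary model of $S$; see \cite[Section 1.1]{zhang01}. It provides a curve $\Gamma\backslash\HH$ covering every component of $S$, and a polarised abelian scheme over it, defined over a number field. The fibres $A_z$ are given by complex structures $j_z$ on a fixed torus $H_\R/H_\Z$, where $H_\Q$ is a $B$-module and $j_{\gamma z}=\gamma j_z\gamma^{-1}$. As the base is compact, the Faltings height of $A_z$ is $O(h)$.

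Lift $a$ and $b$ to $z$ and $\gamma z$, with $\gamma\in B^\times$. Then $A_z$ and $A_{\gamma z}$ are isogenous. By Masser and W\"ustholz \cite{mw} there is an isogeny $\varphi$ between them of degree $e\ll([F(a,b):F]h(a))^{O(1)}$. Since $z$ is not CM, its Mumford--Tate group contains the norm one group of $B$, so $\gamma^{-1}\varphi$ commutes with $B$. For the order $\OO'=B\cap\mathrm{End}(H_\Z)$ we obtain
\[
\gamma\OO'\gamma^{-1}=\varphi\OO'\varphi^{-1}\subset e^{-1}\OO'.
\]
This bounds the displacement of $\gamma$ in every tree, and gives $\delta(a,b)\ll e^{O(1)}$.
\end{proof}

\subsection{The height pairing}
The upper bound in (ii) is Mumford's inequality \cite{mumford}. What matters is that its error term is almost as small as $1/N$.

\begin{proposition}\label{pairing}
Statement \textup{(ii)} holds.
\end{proposition}
\begin{proof}
We may work on one geometric component of $X$. At a prime $\fp\mid\fn_0$, replace the metric on $\omega_S$ by the one pulled back from $X_0(\fn_i)$, where $\fp\nmid\fn_i$. Let $\overline{L}$ be the pullback of this metrised bundle by $p_1$. It has degree $m\gg N$, its self-intersection is $O(m)$, and its height is $h+O(1)$. Let $\mu_v$ be its curvature divided by $m$, and let $g_v$ be the Green function of $\mu_v$, with mean zero. For $x\neq y$ the Hodge index theorem, in the adelic form of \cite{zhang93}, gives
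\begin{equation}\label{hodge}
\langle x,y\rangle=-\sum_vg_v(x,y)+\frac{h(x)+h(y)+O(1)}{m}.
\end{equation}
For $x=y$ the sum is replaced by the degree of the tangent line at $x$ with the metrics defined by the $g_v$. That degree is
\[
-h(x)+\sum_v\lim_{y\to x}(g_v-\pi_v)(x,y)+O((\log N)^2).
\]
It therefore suffices to find constants $\alpha_v,\beta_v\geq0$ with
\[
g_v\geq-\alpha_v,\qquad|g_v-\pi_v|\leq\beta_v,\qquad\sum_v\alpha_v\ll N^{-1+\eps},\qquad\sum_v\beta_v\ll N^\eps.
\]
At a finite place not dividing $\fD\fn$ the reduction is good and $g_v=\pi_v$. We treat the other places in turn.

\emph{Infinite places.} As in \cite{jk}, write $g_v=2\pi\int_0^\infty(K_t-1/\mathrm{vol})\,dt$, where $K_t$ is the heat kernel. The injectivity radius of $X$ is bounded below. So is the first eigenvalue, by the Jacquet--Langlands correspondence and \cite{gelbart}. Hence $|K_t-1/\mathrm{vol}|\ll e^{-ct}$ for $t\geq1$, and $2\pi\int_0^1K_t\,dt=\pi_v+O(1)$. This gives $\beta_v\ll1$. Using only $K_t\geq0$ for $t\leq c^{-1}\log N$, we find $\alpha_v\ll(\log N)/N$.

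\emph{Lower bound above $\fp\mid\fD$.} By \cite{cerednik}, $X$ is a Mumford curve at $v$. Its skeleton is an $(\Nm\fp+1)$-regular graph with $\gg N$ vertices, and $\mu_v$ is the uniform measure on the vertices. By the minimum principle, the minimum of $g_v$ is attained at a pair of vertices. The adjacency operator is a Hecke operator for a definite quaternion algebra, so the Laplacian again has a uniform spectral gap. The heat kernel of the graph gives $\alpha_v\ll(\log N)/N$ as before.

\emph{Lower bound above $\fp\mid\fn$.} Write $\fn=\fp^k\fn'$ with $\fp\nmid\fn'$, and put $P=\Nm\fp$. A point of $X$ is a chain $(a_0,\ldots,a_k)$ of $\fp$-neighbours on $X'=X_0(\fn')$, without backtracking. Let $\nu_j$ be the curvature of the pullback of $\omega_{X'}$ by $a_j$, divided by $m$. Then $\nu_0=\mu_v$. The curve $X'$ has good reduction, and $\nu_j$ is the law of a random chain whose $j$-th member is the generic point of the special fibre.

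By the congruence relation \cite{carayol}, exactly one of the $P+1$ neighbours of such a generic point reduces to its Frobenius image. Call the step to this neighbour an $\mathsf F$-step. The other $P$ steps, which we call $\mathsf V$-steps, are the reverses of $\mathsf F$-steps. An $\mathsf F$-step after a $\mathsf V$-step would backtrack. So a chain ending with an $\mathsf F$-step consists of $\mathsf F$-steps only, and is determined by $a_0$. These chains form a single Berkovich point $\zeta$ of our component. The last step is a $\mathsf V$-step with probability $P/(P+1)$ for $\nu_{k-1}$ and with probability $1/(P+1)$ for $\nu_k$. Given the last step, the two laws agree. Hence
\[
P\nu_k-\nu_{k-1}=(P-1)\delta_\zeta.
\]
By Lemma \ref{split}, the $k+1$ metrics on $\omega_X$ differ by factors $N^{O(1)}$. So $\delta_\zeta-\mu_v$ is the Laplacian of a function of size $O((\log N)/N)$. It follows that $g_v$ differs by $O((\log N)/N)$ from the Green function of $\delta_\zeta$, which is non-negative. This gives $\alpha_v\ll(\log N)/N$.

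\emph{Upper bound at the finite places.} The disc $U_v(x)$ does not meet the support of $\mu_v$, which lies above the skeleton of $S$. If $\xi$ is its boundary point, then
\[
g_v(x,y)-\pi_v(x,y)=g_v(\xi,y)\quad\text{and}\quad-\alpha_v\leq g_v(\xi,y)\leq g_v(\xi,\xi).
\]
The sum of $g_v(\xi,\cdot)$ over the fibre of $p_1$ through $\xi$, with multiplicities, is the Green function of $S$ at $(p_1\xi,p_1\xi)$. This is at most $\log(1/\rho_v)+O(1)$. Every term of the sum is at least $-\alpha_v$, so
\[
g_v(\xi,\xi)\leq\log(1/\rho_v)+O(1)+\alpha_v\deg p_1\ll N^\eps.
\]
Only $O(\log N)$ primes divide $\fD\fn$, so the proof is complete.
\end{proof}

\subsection{Congruences between unrelated points}\label{unrelated}
\subsubsection{Introduction}
A point of $X$ gives a point of $S^2$, together with an identification of the level structures of its two coordinates at each auxiliary prime $\fl$. It therefore lifts to a cover $\Sigma$ of $S^2$ of large degree. If $x$ is close to $y$ at some place, then their lifts lie on the same sheet of $\Sigma$. As this is one sheet among many, a function of low degree can vanish to high order along it. The product formula then bounds $\pi(x,y)$, unless the function vanishes at $(x,y)$. In that case we pass to its zero locus and start again.

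\subsubsection{Precise formulation}
Let $\kappa\geq N^\eta$. We call a number \emph{small} if it is at most $\kappa^{O(1)}$. A subvariety of a power of $S$ is small if its degree and height in a fixed projective embedding are small. We use two standard facts.
\begin{itemize}
\item[(a)] Let $Z$ be small. Take a section of a small power of a fixed ample metrised bundle, such that the logarithms of its sup norms have a small sum. If it does not vanish on $Z$, then the components of its zero locus on $Z$ are small. The components of the intersection of two small varieties are also small. This is the arithmetic B\'ezout theorem \cite{bgs}.
\item[(b)] An irreducible variety of small degree is small if and only if it contains a Zariski dense set of points of small height. This is Zhang's inequality \cite{zhang95}.
\end{itemize}
By (b) and Proposition \ref{isogeny}, a Hecke curve of small degree is small.

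We use primes $\fl\nmid\fD\fn$ of prime norm $\ell\geq13$ which split in a fixed extension of $F$. This extension is chosen so that all reduced norms from the Fuchsian groups of $S$ become squares. By strong approximation, full level structure at $\fl$ then gives a connected Galois cover of each component of $S$ with group $G=\mathrm{PSL}_2(\F_\ell)$. The next lemma is a quantitative form of a monodromy argument used by Edixhoven \cite{edixhoven}.

\begin{lemma}\label{monodromy}
Let $Z\subset S^4$ be irreducible of small degree. Suppose that the $i$-th coordinate is not constant on $Z$, and that no projection of $Z$ to a pair containing $i$ is a Hecke curve. Then for all but a small number of primes $\fl$, the monodromy of the smooth locus of $Z$ in $G^4$ contains the $i$-th factor.
\end{lemma}
\begin{proof}
After cutting by very general hyperplanes we may assume that $Z$ is a curve. For each non-constant coordinate the monodromy in $G$ has small index. Proper subgroups of $G$ have index greater than $\ell$, so it is all of $G$ unless $\ell$ is small. As $G$ is simple, Goursat's lemma reduces us to the following claim. If $W\subset S^2$ is a curve of small degree which is neither a fibre nor a Hecke curve, then its monodromy in $G^2$ is the graph of an automorphism for only a small number of $\fl$.

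Fix a semialgebraic triangulation of $S(\CC)$. By \cite[Theorem 5.43]{bpr}, $W(\CC)$ has a triangulation with a small number of simplices, compatible with its singular points and with both preimages of the fixed triangulation. The fundamental group of the complement of the vertices is thus generated by loops crossing a small number of triangles. Each triangle has bounded diameter in both uniformisations. So the two adjoint monodromy representations $r_1$ and $r_2$, on the trace zero part of $B$, send these generators to matrices of small logarithmic height.

Consider the linear equations $Tr_1(\gamma)=r_2(\gamma)T$ in the nine entries of $T$, with $\gamma$ running over the generators. By the theorem of Andr\'e and Deligne (see \cite{andreMT}, \cite{moonen}), the monodromy of $W$ is Zariski dense in $\mathrm{PGL}_2\times\mathrm{PGL}_2$. So $T=0$ is the only solution, and some $9\times9$ minor of the system is non-zero. Every automorphism of $G$ comes from $\mathrm{PGL}_2(\F_\ell)$, so a graph gives a non-zero solution modulo $\fl$. Then $\fl$ divides the minor, which has small height.
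\end{proof}

\begin{lemma}\label{generic}
There is a constant $A_1$ with the following property. Let $x,y\in X(\Qb)$, where $x$ is not CM, $h(x)\geq\kappa^{A_1}$ and $h(y)\leq2h(x)$. Suppose that for $i=1$ or $i=2$ we have $\delta(p_ix,b)>\kappa^{A_1}$ for each $b\in\{p_{3-i}x,p_1y,p_2y\}$. Then $\pi(x,y)\leq h(x)/\kappa$.
\end{lemma}
\begin{proof}
We may assume that $\kappa$ is an integer and that $x$ and $y$ lie on the same component.

\emph{Step 1: charts.} Fix two functions $t$ on $S_{\Qb}$ whose differentials have disjoint sets of zeros and poles. For each of them, embed the complement $Y$ of this set as a closed curve in affine space. Let $\Lambda_v$ be the maximum of 1 and the absolute values of the coordinates. There are constants $c_v\geq1$, almost all equal to 1, such that every point of $S(\CC_v)$ has $\Lambda_v\leq c_v$ in one of the two charts. Divide the places into four classes according to the charts which serve for $p_1y$ and $p_2y$. It suffices to prove
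\begin{equation}\label{class}
\sum_{v\in\mathcal V}\pi_v(x,y)\leq h(x)/4\kappa
\end{equation}
for each non-empty class $\mathcal V$. Let $Y_1,Y_2$ be the relevant components of its charts, and put $\mathbf Y=Y_1\times Y_2$. Then
\[
P=(p_1y,p_2y,p_1x,p_2x)\in\mathbf Y\times\mathbf Y.
\]
We extend $\Lambda_v$ to this product by taking the maximum. Proposition \ref{isogeny} gives $\sum_v\log\Lambda_v(P)\ll h(x)$.

Suppose that \eqref{class} fails. We show that if $P$ lies on a small irreducible $Z\subset\mathbf Y\times\mathbf Y$, then it lies on a smaller such variety. This is used at most five times, so the exponents in the word ``small'' stay bounded, and we choose $A_1$ larger than all of them. Since $P$ does not have small height, this gives a contradiction.

\emph{Step 2: the cover.} By (b), the last two coordinates are not constant on $Z$. By the hypothesis on $\delta$, Lemma \ref{monodromy} applies to the coordinate $p_ix$. Choose a prime $\fl$ for which its conclusion holds, with $\ell\geq\kappa^{24}$ and $\ell$ small. Put $R=\#G$, and let $\widetilde Y_j\to Y_j$ be the covers of level $\fl$. Their pullbacks to $X$ agree after a relabelling of $\PP^1(\F_\ell)$. So $(p_1,p_2)$ lifts, above $\mathbf Y$, to
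\[
\Sigma=(\widetilde Y_1\times\widetilde Y_2)/G,
\]
which is \'etale of degree $R$ over $\mathbf Y$. Let $\tilde x,\tilde y\in\Sigma$ be the images of $x$ and $y$.

On $\widetilde Y_j$ the Hecke correspondence at $\fl$ splits into maps $u_L$ to $S$, indexed by $L\in\PP^1(\F_\ell)$. Fix a holomorphic differential $\vartheta$ which is non-zero on every component of $S$, and put $\xi_L^{(j)}=u_L^*\vartheta/dt$. For each $j$ these functions are distinct. Otherwise they would all agree, as $G$ is doubly transitive. Then $\vartheta$ would be invariant under the lattices attached to two adjacent vertices of the tree at $\fl$, and these generate a dense subgroup of $\mathrm{PSL}_2(\R)$. Define a regular function on $\Sigma$ by
\[
\phi=\sum_L\xi_L^{(1)}\xi_L^{(2)}.
\]

Choose a point above $P$ on the normalisation of $Z$. Pull back the covers $\Sigma\times\mathbf Y$ and $\Sigma\times\Sigma$ to this normalisation, and let $Z_1$ and $Z_2$ be the components determined by $\tilde y$ and by $(\tilde y,\tilde x)$. By the choice of $\fl$, the cover $Z_2\to Z_1$ has degree $R$.

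We claim that $\phi$, taken on the second factor $\Sigma$, generates its function field. Say $i=1$. The conjugates of $\phi$ are the scalar products $g\xi^{(1)}\cdot\xi^{(2)}$ for $g\in G$. Suppose that those for $g$ and $g'$ agree. Applying the monodromy, we see that $(g^{-1}-g'^{-1})\xi^{(2)}$ is orthogonal to all $G$-translates of $\xi^{(1)}$. At a general point the span of these translates contains the vectors of sum zero, since these form an irreducible representation. Hence $g^{-1}\xi^{(2)}=g'^{-1}\xi^{(2)}$. The entries of $\xi^{(2)}$ are distinct, so $g=g'$. This proves the claim.

\emph{Step 3: the auxiliary function.} Enlarge the $c_v$ to account for the radii which Lemma \ref{split} gives for $\widetilde Y_j\to Y_j$. The sum $\sum_v\log c_v$ remains small. We say that a regular function on a cover of $\mathbf Y\times\mathbf Y$ has \emph{size} $k$ if $|f|_v\leq(c_v\Lambda_v)^k$ at all points and all places. By Lemma \ref{split}, $\phi$ has size $O(1)$. Around each point of $\mathbf Y$, the functions $t$ are coordinates on a polydisc of radius $(c_v\Lambda_v)^{-O(1)}$ over which $\Sigma$ splits.

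For $0\leq a<R$ and an integer $T$, define a function $\theta_a$ on $\Sigma\times\mathbf Y$ as follows. Take the Taylor polynomial of $\phi^a$ of total degree less than $T$ at the first point, and evaluate it at the $t$-coordinates of the second. By Cauchy's inequality, each of its terms has size $O(R+T)$.

Let $H(k)$ be the dimension of the space spanned on $Z_1$ by the functions of size $k$ on $\Sigma\times\mathbf Y$. Their poles have order $O(k)$, so $1\leq H(k)\ll(Rk)^4$. Put $k_j=R\kappa^{3j}$. If we had $H(k_{j+1})\geq RH(k_j)$ for all $0\leq j<20$, then $R^{20}\ll R^8\kappa^{240}\leq R^{18}$, which is false. So there is a small $k\geq R$ with
\[
H(\kappa^3k)<RH(k).
\]
Take $T=\kappa^2k$, and choose $H(k)$ functions $f_b$ of size $k$ which are linearly independent on $Z_1$. The $RH(k)$ products $f_b\theta_a$ are sums of functions of size $\kappa^3k$. They therefore satisfy a non-trivial relation
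\begin{equation}\label{relation}
\sum_{a,b}u_{ab}f_b\theta_a=0\quad\text{on }Z_1.
\end{equation}
By (b), this can be tested at a small number of points of small height. Cramer's rule then gives a solution $(u_{ab})$ of small height. Put
\[
\Phi=\sum_{a,b}u_{ab}f_b\phi^a,
\]
a function on $\Sigma\times\Sigma$. By Step 2 it does not vanish identically on $Z_2$.

\emph{Step 4: the product formula.} Write $|u|_v=\max|u_{ab}|_v$. At every place,
\[
|\Phi(\tilde y,\tilde x)|_v\leq|u|_v(c_v\Lambda_v(P))^{O(k)}.
\]
Suppose that $v\in\mathcal V$ and that $\pi_v(x,y)$ exceeds a large multiple of $\log c_v$. By Schwarz's lemma, a disc containing $x$ and $y$ maps into the polydisc around $(p_1y,p_2y)$ of radius $c_v^{O(1)}e^{-\pi_v(x,y)}$. So $\tilde x$ lies on the sheet through $\tilde y$. Subtracting \eqref{relation} from $\Phi$ leaves only the remainders of the Taylor series. The bound above thus improves by a factor $(c_v^{O(1)}e^{-\pi_v(x,y)})^T$. If $\Phi(\tilde y,\tilde x)\neq0$, the product formula gives
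\[
T\sum_{v\in\mathcal V}\pi_v(x,y)\ll k\,h(x)+\kappa^{O(1)}.
\]
This implies \eqref{class}. We conclude that $\Phi(\tilde y,\tilde x)=0$.

\emph{Step 5: the smaller variety.} Over the normalisation of $Z$, suppose that $\Phi$ vanishes identically on exactly $e$ of the $R^2$ sheets of $\Sigma\times\Sigma$. Let $\Psi$ be the coefficient of the $e$-th power of the variable in the characteristic polynomial of $\Phi$ over $\mathbf Y\times\mathbf Y$. Then $\Psi$ does not vanish identically on $Z$. It vanishes at $P$, because $\Phi$ has a further zero there on $Z_2$. By the size estimates, $\Psi$ is a section of a small multiple of the boundary divisor, which is ample, and it satisfies the hypothesis of (a). So $P$ lies on a small proper subvariety of $Z$, as required.
\end{proof}

\subsection{Congruences between parallel points}
Lemma \ref{generic} does not apply when $y$ is a small Hecke translate of $x$. In that case $x$ can be close to $y$ only by being close to a CM point.

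\begin{lemma}\label{parallel}
There is a constant $A_2$ with the following property. Let $x\neq y$ be $K$-parallel, where $K\geq N^\eta$. Then there is a set $\mathcal Z$ of at most $K^{A_2}$ CM points of $X$, of height at most $K^{A_2}$, such that
\[
\pi(x,y)\leq K^{A_2}\Bigl(1+\sum_{z\in\mathcal Z}\pi(x,z)\Bigr).
\]
\end{lemma}
\begin{proof}
In this proof ``small'' means $K^{O(1)}$. Both $p_1$ and $p_2$ are injective on the subdisc of $U_v(x)$ of radius $\rho_v$. So if $p_ix=p_iy$ for some $i$, then $\pi(x,y)\ll(\log N)^2$. Assume that this is not the case.

In each tree, the path of $y$ lies in the union of the path of $x$ and the two geodesics joining corresponding endpoints. The Hecke curve $W\subset X^2$ through $(x,y)$ therefore has small degree over $X$. Its images $W_1,W_2\subset S^2$ under $p_1$ and $p_2$ are small Hecke curves, not contained in the diagonal. Let $\mathcal Z=\{z:(z,z)\in W\}$. Its points are CM. By (a) they have small height, and there is only a small number of possible pairs $(p_1z,p_2z)$.

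We count the points of $X$ above one such pair. Two of them can be represented with the same point of $\HH$ and the same initial vertices. Their terminal vertices then differ by an element $\beta$ of the CM field fixing that point. This element moves a vertex by at most $2v_\fp(\fn)$ in each tree, so the numerator of the ideal $(\beta/\overline\beta)$ divides $\fn^2$. Also $\beta/\overline\beta$ has absolute value 1 at all infinite places. This leaves $O(N^\eps)$ possibilities for $\beta$ modulo $F^\times$. Hence $\#\mathcal Z$ is small.

By (b) and Cramer's rule, there is a form of small degree and height on $S^2$ which vanishes on $W_1$ and on no component of the diagonal. Let $q$ be its restriction to the diagonal and $e$ the number of its zeros. There are constants $c_v\geq1$, with $\sum_v\log c_v$ small, such that
\begin{equation}\label{loj}
\|q(a)\|_v\leq c_v\rho\ \text{ if }(a,b)\in W_1\text{ and }b\in U_v(a,\rho),\qquad\sup_{U_v(a,\rho)}\|q\|_v\geq\rho^e/c_v.
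\end{equation}
The first inequality is the mean value inequality. The second follows by writing $-\log\|q\|_v$ as a constant plus the sum of the Green functions of its $e$ zeros.

Enlarge $c_v$ to account for $\rho_v$ and for Lemma \ref{split} applied to the normalisation of $W$ over $X$. Suppose that $\pi_v(x,y)>\log c_v$. On the subdisc $U'\subset U_v(x)$ of radius $1/c_v$, the correspondence $W$ has a branch $\tau\colon U'\to U_v(x)$ with $\tau(x)=y$. The function $f=s\circ\tau-s$ is bounded, its zeros lie in $\mathcal Z$, and $|f(x)|_v=e^{-\pi_v(x,y)}$. Let $\rho$ be the radius of the largest disc about $x$ in $U'$ without zeros of $f$. Then
\[
\log(1/\rho)\leq\log c_v+\sum_{z\in\mathcal Z}\pi_v(x,z).
\]
For finite $v$, $|f|_v$ is constant on this disc. For infinite $v$, Harnack's inequality gives $|f|_v\leq2e^{-\pi_v(x,y)/3}$ on the disc of half the radius. Comparing the two inequalities in \eqref{loj}, we find
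\[
\pi_v(x,y)\ll e\bigl(\log(1/\rho)+\log c_v\bigr).
\]
Summing over $v$ completes the proof.
\end{proof}

\begin{proposition}\label{congruences}
Statement \textup{(iii)} holds.
\end{proposition}
\begin{proof}
Put $K=\kappa^{A_1}$ and take $A$ large, so that $\delta(p_1x,p_2x)=N>K^2$. If Lemma \ref{generic} does not apply, then each $p_ix$ has $\delta\leq K$ to one of the $p_jy$. This cannot be the same $p_jy$ for both $i$. As $x$ and $y$ are not $K$-crossed, they are $K$-parallel. Apply Lemma \ref{parallel}. A CM point is not isogenous to $x$, so Lemma \ref{generic} applies to $x$ and each $z\in\mathcal Z$, with $2\kappa K^{2A_2}$ in place of $\kappa$. This gives $\pi(x,y)\leq K^{A_2}+h(x)/2\kappa\leq h(x)/\kappa$.
\end{proof}

\section{Results for non-symmetric curves}
\subsection{Galois orbits}
\begin{proof}[Proof of Theorem \ref{orbits}]
Let $(a,b)\in C$ be such a point, of degree $d$. It suffices to show that $d\geq\delta(a,b)^c$ when $\delta(a,b)$ is large, so suppose the contrary. In each tree, join the initial vertices of $a$ and $b$, and prolong the path by $v_\fp(\fn_0)$ steps. This gives a point $x\in X_0(\fn)$ with $N=\delta(a,b)\Nm\fn_0$, for which $\delta(p_1x,a)$ and $\delta(p_2x,b)$ are bounded. There are boundedly many choices for $x$, so it has degree $O(d)$.

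Fix $\beta>0$. If $c$ is small enough, Theorem \ref{lowdegree} gives $\sigma$ with
\[
\delta(a,b^\sigma)\ll N^\beta\quad\text{and}\quad\delta(b,a^\sigma)\ll N^\beta.
\]
Let $W_1$ and $W_2$ be the Hecke curves through these two pairs. Then $(a,b)$ lies on the curve $C'$ obtained by exchanging the coordinates of $C^\sigma$ and applying $W_1\times W_2$. There are finitely many curves $C^\sigma$. By Proposition \ref{isogeny} and fact (b) of Section \ref{unrelated}, the components of $C'$ have degree and height $N^{O(\beta)}$. None of them is $C$, because $C$ is not symmetric. By (a) we obtain $h(a)\ll N^{O(\beta)}$. Proposition \ref{isogeny} now gives $N\ll N^{O(\beta+c)}$, which is false for small $\beta$ and $c$.
\end{proof}

\subsection{Counting}
We finish with the Pila--Zannier strategy, following \cite{hp12}. By a \emph{relation} at $P=(a_1,\ldots,a_n)\in C$ we mean either a CM coordinate $a_i$, or a pair of isogenous non-CM coordinates $a_i,a_k$. Its \emph{complexity} is the norm of the discriminant of the CM order in the first case, and $\delta(a_i,a_k)$ in the second. By the hypothesis on $C$, every relation involves a non-constant coordinate. Only finitely many points of $C$ have a relation of bounded complexity.

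Represent the points of each component of $S$ by points $z$ in a fixed closed disc $\mathcal K\subset\HH$. A relation of complexity $N$ takes the form
\begin{equation}\label{gamma}
\gamma z_i=z_k,
\end{equation}
where $i=k$ and $\gamma\notin F$ in the CM case. Here $\gamma$ lies in a fixed order of $B$, and its reduced norm has norm $\ll N^{O(1)}$. We may multiply $\gamma$ by a unit of $F$ to balance the conjugates of its reduced norm. Since $\mathcal K$ is compact and $B$ is definite at the other real places, the coordinates of $\gamma$ in a $\Z$-basis of the order are then $\ll N^{O(1)}$.

\begin{lemma}\label{two}
Let $C$ be as in Theorem \ref{main}, and let $P\in C$ be a point of degree $d$ on a special subvariety of codimension at least $2$. Then $P$ has two distinct relations of complexity $\ll d^{O(1)}$.
\end{lemma}
\begin{proof}
The point has at least two relations. A CM relation has complexity $\ll d^{O(1)}$, by Shimura reciprocity and the Brauer--Siegel theorem. If there is no CM relation, then there are either two disjoint isogenous pairs or three mutually isogenous coordinates. In both cases some isogenous pair omits the index common to the symmetric pairs. Theorem \ref{orbits} bounds its complexity by $O(d^{O(1)})$.

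So one relation always satisfies the bound. By \eqref{gamma} it places $(a_i,a_k)$ on a Hecke curve of degree $\ll d^{O(1)}$, which does not contain the corresponding image of $C$. By (a), a non-constant coordinate of $P$ has height $\ll d^{O(1)}$, and hence so do all coordinates. Proposition \ref{isogeny} now bounds the complexity of every isogenous pair.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Suppose that there are infinitely many such points $P$. By Lemma \ref{two} their degrees $d$ are unbounded. We may assume that the two relations always involve the same indices. Let $\mathcal W$ be the set of triples
\[
(\gamma,\gamma',z)\in(B\otimes\R)^\times\times(B\otimes\R)^\times\times\mathcal K^n
\]
such that $z$ maps to $C$ and satisfies the two equations \eqref{gamma}. For a CM relation we require the matrix at the split place to be non-scalar. This set is definable in $\R_{\mathrm{an}}$. The conjugates of $P$ over a field of definition of $C$ give points of $\mathcal W$ with $\gg d$ different values of $z$, and with integral $(\gamma,\gamma')$ of height $\ll d^{O(1)}$.

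We apply \cite[Corollary 7.2]{hp16}. It says that if the points of $\mathcal W$ with $(\gamma,\gamma')$ rational of height at most $T$ give more than $c(\eps)T^\eps$ values of $z$, then $\mathcal W$ contains a definable path along which $(\gamma,\gamma')$ is semialgebraic and $z$ is not constant. For large $d$ we obtain such a path.

Let $I$ be the set of non-constant coordinates occurring in the two relations. No two constant coordinates are isogenous. So along the path, the two equations express two of the $z_i$ with $i\in I$ algebraically in terms of the others and of $(\gamma,\gamma')$. The entries of $(\gamma,\gamma')$ generate a field of transcendence degree at most 1. The $z_i$ with $i\in I$ are therefore algebraically dependent along the path, and hence on a branch of the preimage of $C$ in $\HH^n$.

On the other hand, no two of these coordinates are related by a Hecke curve on $C$. By the theorem of Andr\'e and Deligne, the monodromy of $C$ is Zariski dense in $\mathrm{PGL}_2^I$. It preserves the Zariski closure of the branch in $(\PP^1)^I$, so this closure is all of $(\PP^1)^I$. This is a contradiction.
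\end{proof}

\subsection{Examples}\label{examples}
\begin{lemma}\label{criterion}
If $C\subset S^2$ is symmetric, then the two projections of its normalisation have the same degree and the same set of ramification indices.
\end{lemma}
\begin{proof}
Let $C'$ be the curve obtained from $C^\sigma$ by exchanging the coordinates. Hecke correspondences are \'etale, so the normalisations of $C$ and $C'$ have a common \'etale cover. On it, the $j$-th projections through $C$ and through $C'$ have the same ramification, and pull $\omega_S$ back to the same line bundle. So $C$ and $C'$ have the same ratio of degrees, and the same ramification indices for each $j$. Conjugation preserves these invariants, and passing from $C^\sigma$ to $C'$ interchanges the projections.
\end{proof}

Theorem \ref{main} thus includes all curves satisfying the degree condition of \cite{hp12}. For an example with equal degrees, let $t_1,\ldots,t_n$ be functions over $\Qb$ of the same degree on a component of $S$, with pairwise disjoint branch loci. Suppose that each has a ramification index which none of the others has. Consider the curve
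\[
C\colon\ t_1(a_1)=t_2(a_2)=\cdots=t_n(a_n).
\]
It is smooth, and it is connected because it is built from successive ample divisors. Its projections all have the same degree. The ramification indices of the $i$-th projection are those of the $t_j$ with $j\neq i$, so no pair is symmetric. No coordinate is constant, and no projection is a Hecke curve, since Hecke curves are symmetric. So $C$ lies in no special subvariety of positive codimension, and Theorem \ref{main} applies to it.

\section{The symmetric curves}\label{symmetric}
Theorem \ref{main} leaves out exactly the curves which have two disjoint symmetric pairs, or three symmetric pairs forming a triangle. We do not prove the conjecture for these.

The simplest symmetric curves are those defined over $F$ and stable under $(a,b)\mapsto(b,a)$. Such a curve may contain points whose coordinates are interchanged by the Galois group. If the coordinates are also isogenous, the point comes from a point of half the degree on an Atkin--Lehner quotient. Its sum of conjugates satisfies $D=wD$, and the identity \eqref{afe} then holds for reasons of sign alone. It gives no information.

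This is the only obstruction. The proof of Theorem \ref{orbits} applies to every curve until the symmetry is used. For every $\beta>0$ it gives $c>0$ such that an isogenous non-CM pair $(a,b)$ with $N=\delta(a,b)$ large either has degree at least $N^c$, or is interchanged by a Galois automorphism up to Hecke correspondences of degree $N^{\beta}$. A power lower bound for the degrees of the pairs of the second kind would therefore give the conjecture for all curves over $\Qb$ in $S^n$.

\end{document}
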